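\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathcal L}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\PP}{\mathcal P}
\newcommand{\GS}{\mathcal S}
\newcommand{\DD}{\mathcal D}
\newcommand{\E}{\mathbb E}
\newcommand{\nn}{\mathbf n}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\sumred}{\sideset{}{^*}\sum}

\begin{document}

\title[Two squares, two cubes and two sixth powers]{On sums of two squares, two cubes and two sixth powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R(n)$ be the number of ways of writing $n$ as a sum of two squares, two cubes and two sixth powers of positive integers. We prove that the Hardy--Littlewood asymptotic formula for $R(n)$ holds as $n\to\infty$, with no exceptional set. Wooley had obtained the formula for all but $O((\log x)^{3+\eps})$ integers up to $x$, and the positivity of $R(n)$ for all large $n$ under the Generalised Riemann Hypothesis. We also show that every large $n$ has $\asymp n$ representations as a sum of two squares and four biquadrates, and that each of $x^2+y^3+z^6$ and $x^2+y^4+z^4$ represents a positive proportion of the integers.
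\end{abstract}

\maketitle

\section{Introduction}

Let $(k,l)$ be either $(3,6)$ or $(4,4)$. These are the two solutions of $1/k+1/l=1/2$ with $k\le l$. We denote by $R_{k,l}(n)$ the number of solutions in positive integers of
\begin{equation}\label{maineq}
x_1^2+x_2^2+y_1^k+y_2^k+z_1^l+z_2^l=n.
\end{equation}
Writing $e(t)=e^{2\pi it}$ and $S_j(q,a)=\sum_{r=1}^qe(ar^j/q)$, we define the singular series
$$\mathfrak S_{k,l}(n)=\sum_{q\ge1}\ \sum_{\substack{1\le a\le q\\(a,q)=1}}q^{-6}S_2(q,a)^2S_k(q,a)^2S_l(q,a)^2e(-an/q).$$
The circle method predicts that
\begin{equation}\label{prediction}
R_{k,l}(n)\sim\frac\pi4\,\Gamma\Big(1+\frac1k\Big)^2\Gamma\Big(1+\frac1l\Big)^2\mathfrak S_{k,l}(n)\,n.
\end{equation}
Standard arguments, which we give in section 3, show that there is no local obstruction and that the predicted order of magnitude is an upper bound.

\begin{prop}\label{easy}
For all large $n$ we have $\mathfrak S_{k,l}(n)\asymp1$ and $R_{k,l}(n)\ll n$.
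\end{prop}

The difficulty is in the lower bound. The reciprocals of the exponents in \eqref{maineq} add up to exactly $2$. Hence even square-root cancellation in every Weyl sum would only bound the minor arcs by the size of the main term. Hooley \cite{H81} established the expected formula when one more power is added to the two squares, two cubes and two sixth powers. For the equation itself, the following is due to Wooley \cite[Theorem 1.1]{W13}, \cite[Theorem 1.1]{W14}.

\begin{prop}
Under the Generalised Riemann Hypothesis, $R_{3,6}(n)>0$ for all large $n$. Unconditionally, the formula \eqref{prediction} for $R_{3,6}(n)$ fails for at most $O((\log x)^{3+\eps})$ integers $n\le x$.
\end{prop}

For biquadrates, Friedlander and Wooley \cite{FW} deduced $R_{4,4}(n)>0$ for large $n$ from the Generalised Riemann Hypothesis together with the Elliott--Halberstam conjecture. They also bounded the number of exceptions to \eqref{prediction} by $O(x^{1/4+\eps})$, and Zhao \cite{Z} lowered the exponent to $1/8+\eps$. This leaves the following question.

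\emph{Is \eqref{maineq} soluble for every large $n$, with as many solutions as predicted?}

\begin{thm}\label{main}
As $n\to\infty$ we have
$$R_{3,6}(n)\sim\frac\pi4\,\Gamma\Big(\frac43\Big)^2\Gamma\Big(\frac76\Big)^2\mathfrak S_{3,6}(n)\,n\qquad\text{and}\qquad R_{4,4}(n)\asymp n.$$
In particular, every sufficiently large integer is a sum of two squares, two cubes and two sixth powers of positive integers, and also a sum of two squares and four biquadrates of positive integers.
\end{thm}

There is a companion problem in three variables. Let $\mathcal N_{k,l}(t)$ count the integers up to $t$ of the form $x^2+y^k+z^l$, with $x,y,z\ge1$. Only $\asymp t$ triples are available, so the best one can hope for is $\mathcal N_{k,l}(t)\gg t$. Lower bounds for counting functions of this kind go back to Hooley \cite{H79} and Tenenbaum \cite{T86}, and were developed by Robert \cite{R} and by de la Bret\`eche and Tenenbaum \cite{BT24}. These arguments lose essentially the mean value of the Erd\H{o}s--Hooley $\Delta$-function. The loss currently stands at a power of $\log\log t$. Better estimates for $\Delta$ cannot remove it, since that mean value is unbounded.

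\begin{thm}\label{density}
For all large $t$ we have $\mathcal N_{3,6}(t)\gg t$ and $\mathcal N_{4,4}(t)\gg t$.
\end{thm}

\begin{rmk}
We do not prove \eqref{prediction} for $R_{4,4}(n)$. In that case our argument restricts two variables to a set of small positive density, whereas for $(3,6)$ a set of density one is enough.
\end{rmk}

Several ingredients have earlier sources. We treat the two squares by Hooley's divisor method \cite{H57,H79}, and oscillating divisor sums like those of section 6 are studied in \cite{BT12}. Lemma \ref{large} applies Vaughan's efficient differencing \cite{V89} on the set where a Weyl sum is large; large values of related sums are also considered by Davidson \cite{D}. The dilation of Farey fractions in subsection 5.5 is a device of Liu and Zhao \cite{LZ} and of Br\"udern and Wooley \cite{BW}. Prime factors in prescribed ranges, and high moments of sums over them, are used as in Matom\"aki and Radziwi\l\l\ \cite{MR}. Finally, sorting products by their number of prime factors comes from Erd\H{o}s' work \cite{E} on the multiplication table. We make the cut near $2\log\log N$ with Rankin's trick, obtaining the exponent $\log4-1$, as in Mastrostefano \cite[section 6]{M}.

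\section{Notations and preliminaries}

\subsection{Notations}
Throughout, $N$ is large, $p$ is a prime, and
$$\LL=\log N,\qquad T=\log\log N,\qquad\theta=10^{-8},\qquad K=\LL^\theta,\qquad X=\sqrt N/K.$$
Estimates containing $\eps$ hold for every fixed $\eps>0$. The functions $\tau,\omega,\varphi,\mu$ have their usual meaning, and $\chi$ is the non-principal character modulo $4$. We put $r(m)=\sum_{d\mid m}\chi(d)$ and
$$\Delta(m)=\max_u\#\{d\mid m:e^u<d\le e^{u+1}\},$$
so that $\Delta(ab)\le\Delta(a)\tau(b)$.

We denote by $\nn$ the random squarefree integer in which each prime $p\le N$ occurs independently with probability $1/(p+1)$. Thus $\mathbb P(\nn=a)\asymp1/(a\LL)$ for every possible value $a$.

A starred sum runs over reduced residues. Given a set of integers $\QQ\subset(Q,2Q]$ and a $1$-periodic function $\Psi$, we write
$$\av{\Psi}=\sum_{q\in\QQ}\frac1q\sumred_{a\bmod q}\Psi(a/q).$$
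The fractions $a/q$ occurring here are $(2Q)^{-2}$-separated modulo $1$.

\subsection{Preliminaries}
Besides the upper bound sieve and its fundamental lemma \cite[ch.~6]{IK}, we need the following published results.

\begin{lem}\label{known}
\begin{enumerate}
\item[(i)] If $\mathcal R$ is $\delta$-separated modulo $1$, and $\xi$ runs over the primitive characters of conductor at most $Y$, then
\begin{align*}
\sum_{\alpha\in\mathcal R}\Big|\sum_{m\le M}c_me(\alpha m)\Big|^2&\ll(M+\delta^{-1})\sum|c_m|^2,\\
\sum_\xi\Big|\sum_{m\le M}c_m\xi(m)\Big|^2&\ll(M+Y^2)\sum|c_m|^2.
\end{align*}
\item[(ii)] If $(a,q)=1$ then $S_j(q,a)\ll_jq^{1-1/j}$, and $S_j(q,a)\ll_j\sqrt q$ for prime $q$. For any interval $I\subset[1,P]$,
$$\sum_{z\in I}e(az^6/q)\ll P^{1+\eps}(q^{-1}+P^{-1}+qP^{-6})^{1/32}.$$
\item[(iii)] There is $c_0>0$ such that, for $j\in\{3,4,6\}$, the equation $w_1^j+w_2^j=w_3^j+w_4^j$ has $O(W^{2-c_0})$ solutions with $1\le w_i\le W$ and $\{w_1,w_2\}\ne\{w_3,w_4\}$.
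\item[(iv)] The equation $y_1^3-y_2^3=z_1^6+z_2^6-z_3^6-z_4^6$ has $O(P^4)$ solutions with $1\le y_i\le P^2$ and $1\le z_i\le P$.
\item[(v)] $\sum_{m\le x}\Delta(m)\ll x(\log\log x)^{11/4}$ for $x\ge100$.
\item[(vi)] If $F$ is multiplicative and $0\le F\le1$, then
$$\sum_{m\le x}F(m)\ll x\exp\Big(\sum_{p\le x}\frac{F(p)-1}p\Big).$$
\end{enumerate}
\end{lem}

\begin{proof}
See \cite[ch.~7]{IK} for (i), \cite[ch.~2 and 4]{V97} for (ii), \cite{H80,SW} for (iii), \cite[Lemma 3.1]{W14} for (iv), \cite{KT} for (v) and \cite[ch.~III.3]{T15} for (vi).
\end{proof}

For $j\in\{3,4,6\}$ and any $c$, extracting the power of $p$ from $y$ shows that
\begin{equation}\label{roots}
\text{the roots of }y^j\equiv c\ (\mathrm{mod}\ p^i)\text{ lie in at most }2j\text{ classes modulo }p^{\lceil i/j\rceil}.
\end{equation}
Let $\varrho_2(q)$ be the proportion of pairs $(y,y')$ modulo $q$ with $y^k\equiv y'^k$. It is multiplicative and $\varrho_2(p^i)\le\varrho_2(p)\ll1/p$, so
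\begin{equation}\label{rho2}
\sum_{q\ge1}\varrho_2(q)q^{-1/6}<\infty.
\end{equation}

The next lemma is of the type proved by Shiu \cite{S} and by Nair and Tenenbaum \cite{NT}. We follow their method in order to have the uniformity that we need.

\begin{lem}\label{NT}
Let $s\in\{3,4\}$ and $k_1,\dots,k_s\in\{3,4,6\}$. Let $G(\mathbf y)=b_0\pm y_1^{k_1}\pm\dots\pm y_s^{k_s}$, with $b_0$ an integer and $|b_0|\le N$. Let $\mathcal B$ be the set of integer points in a product of intervals $I_i\subset(0,N^{1/k_i}]$, each of length at least $N^{1/7}$. If $F\ge0$ satisfies $F(ab)\le F(a)\tau(b)^B$ whenever $(a,b)=1$, then
$$\sum_{\mathbf y\in\mathcal B,\ G(\mathbf y)\ne0}F(|G(\mathbf y)|)\ll_B|\mathcal B|\,\E F(\nn).$$
\end{lem}

\begin{proof}
Let $\varrho(d)$ be the proportion of $\mathbf y$ modulo $d$ with $d\mid G(\mathbf y)$. This function is multiplicative, and
$$\varrho(p)=p^{-1}+O(p^{-3/2}),\qquad\varrho(p^i)\ll\min(p^{-2},p^{-i/6})\quad(i\ge2).$$
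The first estimate follows from Lemma \ref{known}(ii), since $s\ge3$. The bound $p^{-2}$ follows by lifting the solutions $\mathbf y\not\equiv\mathbf 0\pmod p$, and the bound $p^{-i/6}$ from \eqref{roots}. Put $Z=N^{1/100}$. For $d\le Z^3$, the proportion of $\mathbf y\in\mathcal B$ with $d\mid G(\mathbf y)$ is $\varrho(d)(1+O(dN^{-1/7}))$.

Write $|G(\mathbf y)|=ab$, where $a$ is the longest product of its initial prime power components, ordered by increasing primes, with $a\le Z^2$. Let $p_0$ be the least prime factor of $b$, with $p_0=\infty$ if $b=1$. Since $F(ab)\le F(1)N^\eps$ and $\E F(\nn)\gg F(1)/\LL$, we may discard any set of proportion $O(N^{-c})$ with $c>0$ fixed.

We first discard the $\mathbf y$ for which $G(\mathbf y)$ is divisible by some $p^i\in(Z,Z^2]$ with $i\ge2$. Their proportion is $\ll\sum_p\min(p^{-2},Z^{-1/6})\ll Z^{-1/12}$. For the others, $p_0\le Z$ implies $a>Z$. Next we discard those with $p_0\le\LL$. Indeed, there are $O(N^\eps)$ integers $a\le Z^2$ composed of primes up to $\LL$, and $\varrho(a)\ll N^\eps Z^{-1/6}$ for those exceeding $Z$.

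Define $j\ge1$ by $Z^{1/j}<p_0\le Z^{1/(j-1)}$, where $j=1$ means $p_0>Z$. Then $j\ll\LL/T$, we have $\tau(b)\le2^{101j}$, and the prime factors of $a$ are at most $Z^{2/j}$. By the upper bound sieve of level $Z$, a given pair $(a,j)$ occurs for a proportion
$$\ll\varrho(a)\frac a{\varphi(a)}\cdot\frac j\LL$$
of the $\mathbf y$. Let $A=101B+1$ and $\delta=Aj/\log Z=o(1)$. Then $1\ll_Be^{-Aj}a^\delta$, because $a>Z$ when $j\ge2$. Moreover
$$\varrho(a)\frac a{\varphi(a)}a^\delta\le\sum_{\substack{a=a_1a_2\\(a_1,a_2)=1}}\frac{\mu^2(a_1)}{a_1}\nu(a_2),$$
where $\nu\ge0$ is multiplicative and supported on the primes $p\le Z^{2/j}$, with
$$\nu(p)\ll_B\frac{\delta\log p}p+p^{-3/2},\qquad\nu(p^i)\ll p^{-3/2-i/50}\quad(i\ge2).$$
Thus $\sum\nu(a_2)\tau(a_2)^B\ll_B1$. Using $F(a)\le F(a_1)\tau(a_2)^B$, we find that a given $j$ contributes $\ll_Bj\,2^{101Bj}e^{-Aj}|\mathcal B|\,\E F(\nn)$. The sum over $j$ converges.
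\end{proof}

To apply the lemma with $F=\Delta$ we need the bound
\begin{equation}\label{EDelta}
\E\Delta(\nn)\ll T^4.
\end{equation}
The values $\nn\le N^T$ contribute $O(T^4)$, by Lemma \ref{known}(v) and partial summation. The others contribute at most $e^{-T}\E[\tau(\nn)\nn^{1/\LL}]\ll1$.

We conclude with two simple bounds for $\av{\cdot}$. The first is a form of Br\"udern's pruning lemma \cite{B}.

\begin{lem}\label{simple}
If $h(\alpha)=\sum_{m\le2N}c_me(\alpha m)$, then
\begin{equation}\label{prune}
\av{|h|^2}\ll|\QQ|\sum|c_m|^2+N^\eps\Big(\sum|c_m|\Big)^2.
\end{equation}
If $h(\alpha)=\sum_{w\le W}c_we(\alpha w^4)$, with $|c_w|\le1$ and $N^{1/6}\le W\le N^{1/4}$, then for every integer $t\ge1$,
\begin{equation}\label{apriori}
\av{|h(t\alpha)|^4}\ll|\QQ|W^2+\tau(t)W^4T^4.
\end{equation}
\end{lem}

\begin{proof}
Extend the sum over $a$ to all residues and use orthogonality. For \eqref{prune}, a non-zero difference $m-m'$ has $O(N^\eps)$ divisors. For \eqref{apriori}, we have to count the pairs $(q,\mathbf w)$ with $q\mid tG(\mathbf w)$, where $G=w_1^4+w_2^4-w_3^4-w_4^4$. There are $O(W^2)$ zeros of $G$. Any other $\mathbf w$ gives at most $\tau(t)\Delta(|G(\mathbf w)|)$ values of $q$, and we apply Lemma \ref{NT} and \eqref{EDelta}.
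\end{proof}

\section{Proof of the introductory result}

\begin{proof}[Proof of Proposition \ref{easy}]
We have $|S_2(q,a)|^2\le2q$, $S_l(q,a)\ll q^{5/6}$ and $\sum_{a\bmod q}|S_k(q,a)|^2=q^3\varrho_2(q)$. Hence the $q$-th term of $\mathfrak S_{k,l}(n)$ is $O(q^{-1/3}\varrho_2(q))$. By \eqref{rho2} the series converges absolutely and uniformly in $n$. It is the product of the $p$-adic densities of \eqref{maineq}, and these are $1+O(p^{-4/3})$.

It remains to bound each density from below, uniformly in $n$. By Hensel's lemma it suffices to solve \eqref{maineq} with $p\nmid x_1$, modulo $p$ if $p$ is odd and modulo $8$ if $p=2$. Take $y_i,z_i\in\{0,1\}$ so that $m=n-y_1^k-y_2^k-z_1^l-z_2^l$ is prime to $p$, and so that $m\equiv1\pmod4$ if $p=2$. Then $m\equiv x_1^2+x_2^2$ has a solution as required.

Finally, an integer $m\ge1$ has $r(m)-\mathbf1_\square(m)$ representations as a sum of two positive squares, where $\mathbf1_\square$ is the indicator of the squares. Since $\E r(\nn)\ll1$, Lemma \ref{NT} with $N=n$ gives $R_{k,l}(n)\ll n$.
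\end{proof}

\section{Proof sketch of Theorems \ref{main} and \ref{density}}

This section is informal and is not used later.

\subsection{The basic set up}
Let $u_1,u_2$ run over the $\asymp\sqrt N$ values of $y^k+z^l$ up to $N$. For Theorem \ref{main} we sum $r(m)$ over $m=N-u_1-u_2$. For Theorem \ref{density} we count the divisors of size about $\sqrt N$ of $m=u_1-u_2$. In both cases we separate the divisors up to $X$, with their complementary divisors, from the \emph{middle divisors}, which lie within a factor $K$ of $\sqrt N$.

\subsection{The divisors up to $X$}
These lead to the mean square of $\sum_ue(\alpha u)$ at fractions $a/q$ with $q\ll X$. Counting divisors bounds the contribution of each dyadic range of $q$ by $NT^{O(1)}$, while we need a total of $o(N)$ from the large $q$. When $q\asymp\sqrt N/L$, this bound can be nearly attained only if a Weyl sum is much larger than its square-root size on a small set. In section 5 we exclude this, provided that $y$ has suitable prime factors. The same argument handles moduli slightly larger than $\sqrt N$ if they lie in a sparse set.

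\subsection{The middle divisors}
If $m$ has noticeably fewer than $2T$ prime factors, then in any factorization $m=dd'$ one factor has noticeably fewer than $T$. It therefore lies in a sparse set, and section 5 applies. The remaining $m$ have density about $\LL^{1-\log4}$. For them we exploit cancellation in the divisor sum. Apart from two terms, which are estimated separately, we bound it by a quantity of mean square about $\LL^{1/3}$. The Cauchy--Schwarz inequality then gives a saving, because $\log4-1>1/3$.

\section{Weyl sums at rational points}

\subsection{The set of admissible variables}
We define a set $\GS=\GS(N)$ of positive integers and a constant $\rho>0$.
\begin{itemize}
\item If $k=3$, then $\GS$ consists of the integers with a prime factor in $(e^{T^{1/4}},e^{T^{1/2}}]$ and a prime factor in $(e^{T^2},e^{T^3}]$. We put $\rho=1$.
\item If $k=4$, let $H=K^{1/100}$ and $J=250000/\theta$, so that $H^J=\LL^{2500}$. Let $\PP_j$ be the set of primes in $(H^j,H^{j+1}]$. Then $\GS$ consists of the integers with exactly one prime factor, counted with multiplicity, in each of $\PP_1,\dots,\PP_J$. We put $\rho=(J+1)^{-1}\prod_{j\le J}\log(1+1/j)$.
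\end{itemize}
For fixed $q$, any $b$, and any interval $I\subset(0,N^{1/k}]$ of length $|I|\gg N^{1/k}$, we have
\begin{equation}\label{equid}
\#\{y\in I\cap\GS:y\equiv b\ (\mathrm{mod}\ q)\}=(\rho+o(1))|I|/q.
\end{equation}
For $k=3$ this holds because the sieve shows that $O(N^{1/3}T^{-1/4})$ integers up to $N^{1/3}$ lie outside $\GS$. For $k=4$, write $y=p_1\cdots p_Jw$ with $p_j\in\PP_j$. Then count the $w$ free of primes in $(H,H^{J+1}]$ by the fundamental lemma, and sum over the $p_j$ by Mertens' theorem.

A \emph{block} is a pair of intervals $I=(sN^{1/k},s'N^{1/k}]$ and $I'=(tN^{1/l},t'N^{1/l}]$, with fixed $0<s<s'\le1$ and $0<t<t'\le1$. Implicit constants may depend on these four numbers. To a block we attach
$$g(\alpha)=\sum_{y\in I\cap\GS}e(\alpha y^k),\qquad f(\alpha)=\sum_{z\in I'}e(\alpha z^l),\qquad\Phi(q)=\frac1q\sumred_{a\bmod q}|g(a/q)f(a/q)|^2.$$
The goal of this section is the following estimate.

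\begin{prop}\label{moduli}
\begin{enumerate}
\item[(a)] For $Y\ge1$ we have $\sum_{Y\le q\le12X}\Phi(q)\ll N(Y^{-1/6}+T^{-2})$.
\item[(b)] If $\mathcal E\subset(X,K^2\sqrt N]$ and $|\mathcal E|\le K^{-50}\sqrt N$, then $\sum_{q\in\mathcal E}\Phi(q)\ll NT^{-2}$.
\end{enumerate}
\end{prop}

\subsection{Large values}
The next lemma says that very little of the fourth moment of a Weyl sum comes from its large values.

\begin{lem}\label{large}
Let $k\in\{3,4\}$, $W\ge N^{1/7}$, $V\ge1$ and $2\le M\le M'\le e^{T^3}$. Let $h(\alpha)=\sum_{w\in\mathcal W}e(\alpha w^k)$, where $\mathcal W\subset[1,W]$ and every element of $\mathcal W$ has a prime factor in $(M,M']$. If $\mathcal R$ is $W^{-k}$-separated modulo $1$ and $|h|^2\ge VW$ on $\mathcal R$, then
$$\sum_{\alpha\in\mathcal R}|h(\alpha)|^4\ll W^{k+2}\big(M^{-1/2}+M'^3/V\big).$$
\end{lem}

\begin{proof}
The large sieve applied to $h^2$ gives $|\mathcal R|\ll W^kV^{-2}$, by Lemma \ref{known}(iii). Let $E\subset\mathbb R/\mathbb Z$ be the union of the intervals of length $W^{-k}$ centred on $\mathcal R$, so that $|E|\ll V^{-2}$. Bounding $|h|^4$ at each centre by its mean and its variation on the interval, we obtain
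$$\sum_{\alpha\in\mathcal R}|h(\alpha)|^4\ll W^k\int_E\big(|h|^4+|\tilde hh|^2\big),\qquad\tilde h=\frac{h'}{2\pi W^k}.$$
It is therefore enough to prove that, for $u(\alpha)=\sum_{y\le W}c_ye(\alpha y^k)$ with $|c_y|\le1$,
\begin{equation}\label{goal}
\|\mathbf1_Euh\|_2\ll W\big(M^{-1/4}+M'^{3/2}V^{-1/2}\big).
\end{equation}

Sort the $w\in\mathcal W$ by their least prime factor $p\in(M,M']$. This gives $h(\alpha)=\sum_ph_p(p^k\alpha)$, where $h_p$ is a Weyl sum over a subset of $[1,W/p]$. In particular $\|h_p\|_4^2\ll W/p$. Let $u_p$ be the part of $u$ with $p\nmid y$. The function $uh-\sum_pu_p(\alpha)h_p(p^k\alpha)$ is a sum over at most $W^2/M$ distinct pairs $(y,w)$. By Lemma \ref{known}(iii) its $L^2$ norm is $O(WM^{-1/2})$.

Now fix $p$, and let $E_p$ be the image of $E$ under multiplication by $p^k$. Then $|E_p|\ll p^kV^{-2}$. Enlarging $E$ to the preimage of $E_p$ and putting $\beta=p^k\alpha$, we get
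$$\int_E|u_p(\alpha)h_p(p^k\alpha)|^2d\alpha\le\int_{E_p}U(\beta)|h_p(\beta)|^2d\beta,$$
where
$$U(\beta)=\sum_{\substack{p\nmid yy'\\p^k\mid y^k-y'^k}}c_y\overline{c_{y'}}\,e\Big(\beta\,\frac{y^k-y'^k}{p^k}\Big).$$
The constant term of $U$ is at most $W$. There are $O(W^2p^{-k})$ pairs $(y,y')$ in the sum. So, by Lemma \ref{known}(iii), the rest of $U$ has squared $L^2$ norm $\ll W^2p^{-k}+W^{2-c_0}\ll W^2p^{-k}$. By Cauchy--Schwarz, the last integral is
$$\ll\big(W|E_p|^{1/2}+Wp^{-k/2}\big)\|h_p\|_4^2\ll W^2\big(p/V+p^{-5/2}\big).$$
Summing the square roots over $p\in(M,M']$ proves \eqref{goal}.
\end{proof}

\subsection{Small moduli and dyadic reduction}
Let $q\le N^{1/10}$. Splitting into residue classes gives $f(a/q)\ll N^{1/l}q^{-1/6}$ for $(a,q)=1$. By orthogonality, $q^{-1}\sum_{a\bmod q}|g(a/q)|^2\ll N^{2/k}\varrho_2(q)$. Hence $\Phi(q)\ll Nq^{-1/3}\varrho_2(q)$, and by \eqref{rho2} these moduli contribute $O(NY^{-1/6})$ to part (a).

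We split the other moduli into sets $\QQ\subset(Q,2Q]$ and put $L=\sqrt N/Q$. There are two cases.
\begin{enumerate}
\item[(A)] $N^{1/10}\le Q\le12X$, so that $L\ge K/12$.
\item[(B)] $X\le Q\le K^2\sqrt N$ and $|\QQ|\le K^{-50}\sqrt N$.
\end{enumerate}
Proposition \ref{moduli} follows by summation once we show that
\begin{equation}\label{dyadic}
\av{|gf|^2}\ll\begin{cases}NT^{-10}&\text{in both cases},\\N\LL^{-2}&\text{in case (A) with }L\ge e^{2T^3}.\end{cases}
\end{equation}

\subsection{A cube and a sixth power}
Let $(k,l)=(3,6)$ and $P=N^{1/6}$. From \eqref{prune} and Lemma \ref{known}(i), (iii), (iv) we have
\begin{equation}\label{three}
\av{|g|^2}+\av{|f|^4}\ll|\QQ|P^2+P^{4+\eps},\qquad\av{|g^2f^4|}\ll(N/Q+Q)P^4.
\end{equation}
In case (B), Cauchy--Schwarz gives $\av{|gf|^2}\ll(K^{-50}P^5\cdot K^2P^7)^{1/2}=NK^{-24}$.

In case (A) with $Q\le P^{2.01}$, we have $Q\ge P^{0.6}$, and so Weyl's inequality gives $|f(a/q)|^2\ll P^{1.97}$. Hence $\av{|gf|^2}\ll NP^{-0.02}$.

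Now let $Q>P^{2.01}$ in case (A). Take $(M,M')=(e^{T^2},e^{T^3})$ if $L\ge e^{2T^3}$, and $(M,M')=(e^{T^{1/4}},e^{T^{1/2}})$ otherwise. Then $L\ge M'^2$. Put $V=L^2M^{-1/4}$, so that $M'^3/V\le M^{-1/2}$. By \eqref{three}, the fractions at which $|g|^2<VP^2$ contribute at most
$$V^{1/2}P\av{|g|^2}^{1/2}\av{|f|^4}^{1/2}\ll V^{1/2}QP^3=NM^{-1/8}.$$
The other fractions are $N^{-1}$-separated. By Lemma \ref{large} with $W=P^2$, their contribution to $\av{|g|^2}$ is
$$\ll(VP^2)^{-1}Q^{-1}P^{10}M^{-1/2}=LP^5V^{-1}M^{-1/2}.$$
Since $\av{|g^2f^4|}\ll LP^7$, their contribution to $\av{|gf|^2}$ is $\ll NLV^{-1/2}M^{-1/4}=NM^{-1/8}$. This proves \eqref{dyadic} for $(3,6)$.

\subsection{Two biquadrates}
Let $k=l=4$ and $P=N^{1/4}$. By \eqref{apriori}, $\av{|f|^4}\ll NT^4$ in both cases. Hence \eqref{dyadic} follows from
\begin{equation}\label{four}
\av{|g|^4}\ll\begin{cases}NT^4/H&\text{in both cases},\\N\LL^{-20}&\text{in case (A) with }L\ge\LL^{5000}.\end{cases}
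\end{equation}
For each $j\le J$ we can write
\begin{equation}\label{decomp}
g(\alpha)=\sum_{p\in\PP_j}h_p(p^4\alpha),\qquad h_p(\alpha)=\sum_{w:\ pw\in I\cap\GS}e(\alpha w^4).
\end{equation}
We shall use that $\sum_{p\in\PP_j}1/p\le1$.

\medskip\noindent\emph{Case (B).} Put $V=K^{24}$. The fractions with $|g|^2<VP$ contribute $\ll|\QQ|V^2P^2\le NK^{-2}$. The others can be split into $O(1+Q^2/N)$ sets that are $N^{-1}$-separated. We apply Lemma \ref{large} to each set with $(M,M')=(K^6,K^7)$, which is allowed because $\PP_{600}\subset(K^6,K^7]$. They contribute $\ll(N/Q+Q)P^2K^{-3}\ll N/K$.

\medskip\noindent\emph{Case (A) with $L<\LL^{5000}$.} Use \eqref{decomp} with $j$ defined by
$$2H^{2j+2}\le L<2H^{2j+4}.$$
Then $48\le j\le J$, and $2p^2\le L\le2H^4p^2$ for $p\in\PP_j$. By \eqref{prune}, the fractions with $|g|^2\le PL/H$ contribute $\ll(PL/H)\,QP=N/H$.

At any other fraction $\alpha=a/q$, call $p$ \emph{heavy} if $|h_p(p^4\alpha)|^2>PL/(4Hp^2)$. The primes that are not heavy contribute at most $|g(\alpha)|/2$ to \eqref{decomp}. Therefore $|g|\le2A_1+2A_2$, where
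$$A_1=\sum_{\substack{p\text{ heavy}\\p\nmid q}}|h_p(p^4\alpha)|,\qquad A_2=\sum_{\substack{p\in\PP_j\\p\mid q}}|h_p(p^4\alpha)|.$$

Fix $p$ and put $W=P/p$. For $p\nmid q$ the points $p^4a/q$ are distinct reduced fractions with denominators in $\QQ$. They are $W^{-4}$-separated, because $2p^2\le L$. We apply Lemma \ref{large} to $h_p$ with $(M,M')=(H^{10},H^{11})$ and $V=L/(4Hp)\ge H^{48}$. This gives
$$\av{\mathbf1_{p\text{ heavy},\ p\nmid q}\,|h_p(p^4\alpha)|^4}\ll Q^{-1}W^6H^{-5}=\frac N{p^4}\cdot\frac L{p^2}\,H^{-5}\ll\frac N{Hp^4}.$$
By Minkowski's inequality, $\av{A_1^4}\ll N/H$.

Let $\omega_j(q)$ count the prime factors of $q$ in $\PP_j$. H\"older's inequality gives $A_2^4\le8^{\omega_j(q)}\sum_p|h_p(p^4\alpha)|^4$. For each $p$ we repeat the proof of \eqref{apriori} with the weight $8^{\omega_j(q)}$ inserted. The zeros of $G$ give $O(QW^2)=O(W^4)$, since $\sum_{q\le2Q}8^{\omega_j(q)}\ll Q$. For the other $\mathbf w$ we use Lemma \ref{NT} with $F=8^{\omega_j}\Delta$. By independence,
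$$\E F(\nn)\le\E[16^{\omega_j(\nn)}]\,\E\Delta(\nn)\ll T^4.$$
Thus $\av{A_2^4}\ll NT^4\sum_{p>H}p^{-4}\ll NT^4/H$.

\medskip\noindent\emph{Case (A) with $L\ge\LL^{5000}$.} Use \eqref{decomp} with $H^j=\LL^{1000}$. Split $\PP_j$ into $O(T)$ sets $\PP\subset(M,2M]$, with $\LL^{1000}\le M\le\LL^{1001}$, and put $W=P/M$. Let $c_w$ be the indicator of the $w$ with $pw\in\GS$; it does not depend on $p\in\PP_j$. Detecting the condition $pw\in I$ by additive characters, we get
$$|h_p(\alpha)|\ll\int_0^1\min(P,\|\beta\|^{-1})\Big|\sum_{w\le W}c_we(\beta w)e(\alpha w^4)\Big|\,d\beta\qquad(p\in\PP),$$
where $\|\beta\|$ is the distance to the nearest integer. By Minkowski's inequality we lose a factor $O((T\LL)^4)$ in total. So it suffices to prove that, for any $h$ as in \eqref{apriori},
\begin{equation}\label{expand}
\av{\Big(\sum_{p\in\PP}|h(p^4\alpha)|\Big)^4}\ll N\LL^{-30}.
\end{equation}
Note that $Q\le W^2$. At most $\LL$ primes divide $q$, so by H\"older's inequality and \eqref{apriori} they contribute $\ll\LL^3MW^4T^4$. This is acceptable.

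For the primes $p\nmid q$, let $E(q)$ be the number of characters $\xi$ modulo $q$ with $|\sum_{p\in\PP}\xi(p)^4|>M^{0.98}$. Let $n_q$ be the number of pairs $w,w'\le W$ with $q\mid w^4-w'^4$. Put $v(a)=|h(a/q)|^2$, so that $\sum_{a\bmod q}v(a)\le qn_q$. Cauchy--Schwarz and Parseval's identity on $(\mathbb Z/q\mathbb Z)^*$ give
\begin{align*}
\frac1q\sumred_a\Big(\sum_{p\nmid q}|h(p^4a/q)|\Big)^4
&\le\frac{M^2}{q\varphi(q)}\sum_{\xi\bmod q}\Big|\sum_{p\in\PP}\xi(p)^4\Big|^2\Big|\sum_av(a)\overline\xi(a)\Big|^2\\
&\le\frac{M^{3.96}}q\sumred_a|h(a/q)|^4+M^4\frac q{\varphi(q)}E(q)n_q^2.
\end{align*}
By \eqref{apriori}, the first term summed over $q$ is $\ll NT^4M^{-0.04}\ll N\LL^{-30}$.

To treat the second term, call a primitive character $\xi$ \emph{exceptional} if $|\sum_{p\in\PP}\xi(p)|>M^{0.98}/2$. Given $2\le Y\le N$, let $i=\lceil2\log Y/\log M\rceil\le\LL$. The Dirichlet polynomial $(\sum_{p\in\PP}\xi(p))^i$ has length at most $(2M)^i$, and the squares of its coefficients add up to at most $(iM)^i$. By the large sieve, the number of exceptional characters of conductor at most $Y$ is
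$$\ll(8iM^{0.04})^i\le M^{0.06i}\le MY^{1/8}.$$
If $\xi$ is counted by $E(q)$, then $\xi^4$ is induced by an exceptional character, since $\omega(q)\le\LL$. Each character modulo $q$ has at most $2\cdot4^{\omega(q)}$ fourth roots. Hence $E(q)\ll N^\eps Q^{1/8}$. Writing $t$ for the conductor of an exceptional character, we also get
$$\sum_{q\in\QQ}E(q)\ll Q\LL^3\sum_{\text{exceptional}}\frac{4^{\omega(t)}}t\ll QM\LL^3.$$
Put $n_q'=n_q-\lfloor W\rfloor$. Then $n_q^2\le2W^2+2n_qn_q'$. Also $n_q\ll N^\eps W^2Q^{-1/4}$ by \eqref{roots}, and $\sum_qn_q'\ll N^\eps W^2$ by the divisor bound. Therefore
$$M^4\LL\sum_{q\in\QQ}E(q)n_q^2\ll M^5\LL^4W^2Q+N^{1+\eps}Q^{-1/8}=\frac{NM^3\LL^4}L+N^{1+\eps}Q^{-1/8}.$$
This is $O(N\LL^{-30})$, which proves \eqref{expand}. The proof of \eqref{four}, and so of Proposition \ref{moduli}, is complete.

\section{The middle divisors}

Fix a smooth even function $\eta\ge0$ of integral $1$ that is positive exactly on $(-1,1)$. Let $(\psi,\kappa)$ be either $(\chi,\eta)$ or $(\mathbf1,\eta')$, where $\mathbf 1$ is the trivial character. We define
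$$\Theta(m;v)=\sum_{d\mid m}\psi(d)\kappa(\log d-v),\qquad\Theta^*(m)=\sup_v|\Theta(m;v)|\ll\Delta(m).$$
For coprime $a,b$ we have
\begin{equation}\label{convol}
\Theta(ab;v)=\sum_{d\mid b}\psi(d)\Theta(a;v-\log d),
\end{equation}
so that $\Theta^*(ab)\le\Theta^*(a)\tau(b)$.

Take two blocks, and write $g_i,f_i,\Phi_i$ for the corresponding functions. Let $u_i=y_i^k+z_i^l$ run, with multiplicity, over $y_i\in I_i\cap\GS$ and $z_i\in I_i'$. Let $m$ denote either $u_1-u_2$ or, when $N$ is an integer, $N-u_1-u_2$. By orthogonality,
\begin{equation}\label{divis}
\#\{(u_1,u_2):d\mid m\}\le\frac1d\sum_{q\mid d}q\,\big(\Phi_1(q)+\Phi_2(q)\big).
\end{equation}

\begin{prop}\label{middle}
We have
$$\sum_{\substack{u_1,u_2\\m\ne0}}\ \int_{\log X}^{\log(N/X)}|\Theta(|m|;v)|\,dv=o(N).$$
\end{prop}

Put $\gamma=1/200$ and $Y_0=\exp(\LL^{1-\gamma})$. Let $\tilde\omega(n)$ count the prime factors of $n$, a repeated prime being counted exactly twice. Let $\omega^+$ and $\tilde\omega^+$ be the parts of $\omega$ and $\tilde\omega$ coming from primes greater than $Y_0$. We define
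$$\lambda(n)=\min\Big(1,\ 2^{\tilde\omega(n)-(2-\gamma)T},\ (3/2)^{\tilde\omega^+(n)-3\gamma T/2}\Big),$$
and call $n$ \emph{rich} if $\lambda(n)=1$. The next lemma supplies the cancellation for rich integers.

\begin{lem}\label{rich}
There is $c>0$ such that $\E[\lambda(\nn)\Theta^*(\nn)]\ll\LL^{-c}$.
\end{lem}

\begin{proof}
Write $\nn=\nn_1\nn_2$, where $\nn_1$ is composed of the primes up to $Y_0$ and $\nn_2$ of the others. The two factors are independent. Separating the two largest terms in \eqref{convol}, we find that
\begin{equation}\label{twoterms}
\Theta^*(\nn)\le2\Theta^*(\nn_1)+\tau(\nn_2)\,\Xi^{1/6},
\end{equation}
where
$$\Xi=\sup_v\sum_{\substack{d_0,d_1,d_2\mid\nn_2\\\text{distinct}}}\ \prod_{i=0}^2|\Theta(\nn_1;v-\log d_i)|^2.$$
By independence and \eqref{EDelta}, the first term in \eqref{twoterms} contributes
$$\ll T^4\,\E\big[(3/2)^{\omega(\nn_2)-3\gamma T/2}\big]\ll T^4\LL^{\gamma(1-3\log(3/2))/2}\ll\LL^{-\gamma/10}.$$

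For $j\in\mathbb Z$ let $b_j=\sup_{|v-j|\le2}|\Theta(\nn_1;v)|^2$, and put $B=\sum_jb_j$. With $j_i=\lfloor\log(d_0/d_i)\rfloor$ we have
$$\Xi\le\sum_{d_0,d_1,d_2}\ \sum_jb_jb_{j+j_1}b_{j+j_2}.$$
We claim that the expected number of triples of distinct divisors of $\nn_2$ with given $(j_1,j_2)$ is $O(\LL^{7\gamma-2})$.

Write $d_i=\prod_{S\ni i}t_S$, with seven pairwise coprime integers $t_S$ indexed by the non-empty sets $S\subset\{0,1,2\}$. The probability that $\prod t_S$ divides $\nn_2$ is at most $\prod t_S^{-1}$. Moreover
$$\big(\log(d_0/d_1),\log(d_0/d_2)\big)=\sum_S\mathbf v_S\log t_S,$$
where each $\mathbf v_S$ is one of $\mathbf0$, $\pm(1,0)$, $\pm(0,1)$, $\pm(1,1)$. If the $\mathbf v_S$ with $t_S>1$ all lay on one line through the origin, two of the $d_i$ would coincide. So there are $S,S'$ with $t_S,t_{S'}>1$ and $\mathbf v_S,\mathbf v_{S'}$ linearly independent. Once the five other factors are fixed, $\log t_S$ and $\log t_{S'}$ are confined to intervals of bounded length. As $t_S$ and $t_{S'}$ have no prime factor up to $Y_0$, the sieve bounds each of the two sums of reciprocals by $O(1/\log Y_0)=O(\LL^{\gamma-1})$. Each of the other five sums is $O(\LL^\gamma)$. The claim follows.

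Thus $\E[\Xi\mid\nn_1]\ll\LL^{7\gamma-2}B^3$. Since $\E\tau(\nn_2)^3\ll\LL^{7\gamma}$, H\"older's inequality gives
\begin{equation}\label{holder}
\E\big[\tau(\nn_2)^2\,\Xi^{1/3}\big]\ll\LL^{7\gamma-2/3}\,\E B.
\end{equation}
Put $\hat\kappa(t)=\int\kappa(v)e^{-itv}dv$. By Sobolev's inequality and Plancherel's theorem,
$$B\ll\int\big(|\Theta(\nn_1;v)|^2+|\partial_v\Theta(\nn_1;v)|^2\big)dv\ll\int(1+t^2)|\hat\kappa(t)|^2\prod_{p\mid\nn_1}|1+\psi(p)p^{it}|^2dt.$$
The expectation of the last product is
$$\prod_{p\le Y_0}\Big(1+\frac{\psi(p)^2+2\psi(p)\cos(t\log p)}{p+1}\Big)\ll\LL\,\Big|L\Big(1+\frac1{\log Y_0}+it,\psi\Big)\Big|^2.$$
The $L$-function is $O(1+|t|)$ if $\psi=\chi$, and $O(|t|+1/|t|)$ if $\psi=\mathbf1$. In the latter case $\hat\kappa(0)=0$. As $\hat\kappa$ is smooth and decays rapidly, we get $\E B\ll\LL$ in both cases.

Finally,
$$\E\lambda(\nn)^2\le\E\lambda(\nn)\le2^{-(2-\gamma)T}\,\E2^{\omega(\nn)}\ll\LL^{1-\log4+\gamma}.$$
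By Cauchy--Schwarz and \eqref{holder}, the second term in \eqref{twoterms} contributes $\ll\LL^{(4/3-\log4+8\gamma)/2}$. The exponent is negative, since $\log4-4/3>0.05$ and $8\gamma=0.04$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{middle}]
The range of integration has length $O(T)$. We consider three classes of $m$.

\emph{Small $m$.} Cut each of the four intervals $I_i,I_i'$ into $\lceil K\rceil$ equal parts. Since $y_1\asymp N^{1/k}$, only $O(K^3)$ of the resulting boxes contain a point with $|m|\le N/K$. By Lemma \ref{NT} and \eqref{EDelta}, such $m$ contribute $O(NT^5/K)$.

\emph{Rich $m$.} The function $F=\lambda\Theta^*$ satisfies the hypothesis of Lemma \ref{NT} with $B=3$. By Lemma \ref{rich}, the terms with $|m|$ rich contribute $O(NT\LL^{-c})$.

\emph{The remaining $m$.} Let $\DD$ be the set of integers $d\in[K^{-3}\sqrt N,K^2\sqrt N]$ such that
$$\omega(d)<(1-\gamma/2)T\qquad\text{or}\qquad\omega^+(d)<3\gamma T/4.$$
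Rankin's trick and Lemma \ref{known}(vi), applied to $(1-\gamma/2)^\omega$ and to $(3/4)^{\omega^+}$, give $|\DD|\ll K^2\sqrt N\LL^{-\gamma^2/8}$. By the choice of $\theta$, it follows that $|\DD|\le K^{-60}\sqrt N$.

Suppose that $N/K<|m|\le3N$ and that $|m|$ is not rich. Only the divisors $d\in[X/3,3N/X]$ affect the integral, and each adds $O(1)$ to it. For such a $d$ put $d'=|m|/d$. Both $d$ and $d'$ lie in $[K^{-3}\sqrt N,K^2\sqrt N]$. Also $\omega(d)+\omega(d')\le\tilde\omega(|m|)$, and likewise for $\omega^+$. So one of $d,d'$ belongs to $\DD$. By \eqref{divis}, these $m$ contribute
$$\ll\sum_qw(q)\big(\Phi_1(q)+\Phi_2(q)\big),\qquad w(q)=\sum_{d\in\DD,\ q\mid d}\frac qd\ll\min(T,\,qK^{-57}).$$
By Proposition \ref{moduli}(a), the moduli $q\le K$ give $O(N/K)$, and those with $K<q\le12X$ give $O(NT(K^{-1/6}+T^{-2}))$. If $q>12X$ and $w(q)\ne0$, then $q=d/j$ with $d\in\DD$ and $j\le K^3$. There are at most $K^{-57}\sqrt N$ such $q$, and by Proposition \ref{moduli}(b) they give $O(N/T)$.
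\end{proof}

\section{The number of representations}

In this section we prove Theorem \ref{main}. Take $N=n$ and $m=N-u_1-u_2$. The region
$$\Omega=\{(s_1,t_1,s_2,t_2)\in(0,1)^4:s_1^k+t_1^l+s_2^k+t_2^l<1\}$$
has volume $\Gamma(1+1/k)^2\Gamma(1+1/l)^2$. Fix a box $\mathcal C$ whose closure lies in $\Omega$. After scaling it determines two blocks, on which $N\ll m\le N$. We shall show that
\begin{equation}\label{box}
\sum_{u_1,u_2}r(m)=\Big(\frac\pi4\rho^2\operatorname{vol}(\mathcal C)\,\mathfrak S_{k,l}(N)+o(1)\Big)N.
\end{equation}

Take $(\psi,\kappa)=(\chi,\eta)$, so that $r(m)=\int_{\mathbb R}\Theta(m;v)\,dv$. By Proposition \ref{middle}, the range $\log X\le v\le\log(m/X)$ contributes $o(N)$ to \eqref{box}. Put $\sigma(t)=\int_{\log t}^\infty\eta(v)\,dv$. This function is non-increasing, equals $1$ for $t\le1/3$ and vanishes for $t\ge3$. As $\eta$ is even, the rest of the integral is
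$$r^\sharp(m)=\sum_{d\mid m}\big(\chi(d)+\chi(m/d)\big)\sigma(d/X).$$
We insert the identities
$$\mathbf1_{d\mid m}=\frac1d\sum_{b\bmod d}e\Big(-\frac{bm}d\Big),\qquad\mathbf1_{d\mid m}\,\chi(m/d)=\frac{2i}{4d}\sum_{b\bmod4d}\chi(b)\,e\Big(-\frac{bm}{4d}\Big),$$
and reduce the fractions to lowest terms. For $(a,q)=1$, the square $S_2(q,a)^2$ equals $\chi(q)q$ if $q$ is odd, $0$ if $q\equiv2\pmod4$, and $2i\chi(a)q$ if $4\mid q$. With $q'=q/(q,4)$, we obtain
$$r^\sharp(m)=\sum_{q\le12X}\beta_q\sumred_{a\bmod q}\frac{S_2(q,a)^2}{q^2}e\Big(-\frac{am}q\Big),\qquad\beta_q=\sum_{j\ge1}\frac{\chi(j)}j\sigma\Big(\frac{jq'}X\Big).$$
The last series alternates with decreasing terms. So $0\le\beta_q\le1$, and $\beta_q\to\pi/4$ for fixed $q$. Summing over $u_1,u_2$ gives
$$\sum_{u_1,u_2}r^\sharp(m)=\sum_{q\le12X}\beta_q\sumred_{a\bmod q}\frac{S_2(q,a)^2}{q^2}(g_1f_1g_2f_2)\Big(\frac aq\Big)e\Big(-\frac{aN}q\Big).$$
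The $q$-th term is $O(\Phi_1(q)+\Phi_2(q))$. By Proposition \ref{moduli}(a), the terms with $q\ge Y$ contribute $O(N(Y^{-1/6}+T^{-2}))$. For fixed $q$, \eqref{equid} gives
$$(g_1f_1g_2f_2)(a/q)=\big(\rho^2\operatorname{vol}(\mathcal C)\,q^{-4}S_k(q,a)^2S_l(q,a)^2+o(1)\big)N.$$
Let $N\to\infty$ and then $Y\to\infty$. The uniform convergence of the singular series yields \eqref{box}.

Lemma \ref{NT} applies to $F=\mathbf1_\square$ and shows that $m$ is a square for only $O(N/\LL)$ of all quadruples $(y_1,z_1,y_2,z_2)$. So we may count solutions of \eqref{maineq} with $r(m)$. A single box in \eqref{box}, together with Proposition \ref{easy}, now gives $R_{k,l}(n)\asymp n$ for both pairs $(k,l)$.

Finally let $(k,l)=(3,6)$, so that $\rho=1$. For each fixed $y_1$, Lemma \ref{NT} in the three other variables bounds the sum of $r(m)$ by $O(N^{2/3})$, uniformly in $y_1$. Only $o(N^{1/3})$ values of $y_1$ lie outside $\GS$, so they contribute $o(N)$. The same holds for $y_2$.

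Cut $(0,1]^4$ into cubes of side $\delta$. We apply \eqref{box} to those whose closure lies in $\Omega$. The other cubes meeting $\Omega$ have total volume $o(1)$ as $\delta\to0$. By Lemma \ref{NT} they contribute at most an absolute constant times this volume times $N$. Letting $N\to\infty$ and then $\delta\to0$, and recalling that $\mathfrak S_{3,6}(n)\gg1$, we obtain the asymptotic formula. \qed

\section{The positive density}

In this section we prove Theorem \ref{density}. Let $N=t/6$, and take both blocks to be $I=(N^{1/k}/2,N^{1/k}]$ and $I'=(N^{1/l}/2,N^{1/l}]$. Consider the integers $x^2+y^k+z^l\le t$ with
$$\sqrt N<x\le2\sqrt N,\qquad y\in I\cap\GS,\qquad z\in I'.$$
By \eqref{equid} there are $\gg N$ such triples. By Cauchy--Schwarz, it suffices to show that
\begin{equation}\label{collision}
x_2^2-x_1^2=m,\qquad m=u_1-u_2,
\end{equation}
has $O(N)$ solutions in these ranges.

There are $O(\sqrt N)$ pairs with $u_1=u_2$. For $(4,4)$ this is Lemma \ref{known}(iii). For $(3,6)$, the pairs with $z_1=z_2$ have $y_1=y_2$, and the others number $O(N^{1/3+\eps})$ by the divisor bound. Hence $m=0$ accounts for $O(N)$ solutions.

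If $m\ne0$, then $x_1+x_2$ is a divisor of $m$ in $(2\sqrt N,4\sqrt N]$, and it determines $x_1$ and $x_2$. Put $D(v)=\sum_{d\mid m}\eta(\log d-v)$. The number of pairs $(x_1,x_2)$ is then $\ll D(\log(3\sqrt N))$. With $(\psi,\kappa)=(\mathbf1,\eta')$ we have $D'(v)=-\Theta(|m|;v)$, so
$$D(\log(3\sqrt N))\le D(\log X)+\int_{\log X}^{\log(N/X)}|\Theta(|m|;v)|\,dv.$$
Summed over $u_1\ne u_2$, the integral is $o(N)$ by Proposition \ref{middle}. By \eqref{divis} and Proposition \ref{moduli}(a), the first term gives
$$\ll\sum_{X/3\le d\le3X}\frac1d\sum_{q\mid d}q\,\Phi(q)\ll\sum_{q\le3X}\Phi(q)\ll N.$$
Thus \eqref{collision} has $O(N)$ solutions, and the theorem follows. \qed

\begin{thebibliography}{99}

\bibitem{BT12} R. de la Bret\`eche and G. Tenenbaum, \emph{Oscillations localis\'ees sur les diviseurs}, J. London Math. Soc. (2) 85 (2012), 669--693.

\bibitem{BT24} R. de la Bret\`eche and G. Tenenbaum, \emph{Mean values of arithmetic functions and application to sums of powers}, arXiv:2403.19320.

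\bibitem{B} J. Br\"udern, \emph{A problem in additive number theory}, Math. Proc. Cambridge Philos. Soc. 103 (1988), 27--33.

\bibitem{BW} J. Br\"udern and T. D. Wooley, \emph{On Waring's problem for larger powers}, J. Reine Angew. Math. 805 (2023), 115--142.

\bibitem{D} M. Davidson, \emph{Linear bounds and restricted moments in Waring's problem}, arXiv:2611.38306.

\bibitem{E} P. Erd\H{o}s, \emph{An asymptotic inequality in the theory of numbers}, Vestnik Leningrad. Univ. 15 (1960), 41--49.

\bibitem{FW} J. B. Friedlander and T. D. Wooley, \emph{On Waring's problem: two squares and three biquadrates}, Mathematika 60 (2014), 153--165.

\bibitem{H57} C. Hooley, \emph{On the representation of a number as the sum of two squares and a prime}, Acta Math. 97 (1957), 189--210.

\bibitem{H79} C. Hooley, \emph{On a new technique and its applications to the theory of numbers}, Proc. London Math. Soc. (3) 38 (1979), 115--151.

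\bibitem{H80} C. Hooley, \emph{On the numbers that are representable as the sum of two cubes}, J. Reine Angew. Math. 314 (1980), 146--173.

\bibitem{H81} C. Hooley, \emph{On a new approach to various problems of Waring's type}, in: Recent progress in analytic number theory, Vol. 1, Academic Press, 1981, 127--191.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, American Mathematical Society, 2004.

\bibitem{KT} D. Koukoulopoulos and T. Tao, \emph{An upper bound on the mean value of the Erd\H{o}s--Hooley Delta function}, Proc. London Math. Soc. (3) 127 (2023), 1865--1885.

\bibitem{LZ} J. Liu and L. Zhao, \emph{Representation by sums of unlike powers}, J. Reine Angew. Math. 781 (2021), 19--55.

\bibitem{M} D. Mastrostefano, \emph{On maximal product sets of random sets}, arXiv:2005.04663.

\bibitem{MR} K. Matom\"aki and M. Radziwi\l\l, \emph{Multiplicative functions in short intervals}, Ann. of Math. (2) 183 (2016), 1015--1056.

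\bibitem{NT} M. Nair and G. Tenenbaum, \emph{Short sums of certain arithmetic functions}, Acta Math. 180 (1998), 119--144.

\bibitem{R} O. Robert, \emph{Sur le nombre des entiers repr\'esentables comme somme de trois puissances}, Acta Arith. 149 (2011), 1--21.

\bibitem{S} P. Shiu, \emph{A Brun--Titchmarsh theorem for multiplicative functions}, J. Reine Angew. Math. 313 (1980), 161--170.

\bibitem{SW} C. M. Skinner and T. D. Wooley, \emph{Sums of two $k$th powers}, J. Reine Angew. Math. 462 (1995), 57--68.

\bibitem{T86} G. Tenenbaum, \emph{Fonctions $\Delta$ de Hooley et applications}, in: S\'eminaire de th\'eorie des nombres, Paris 1984--85, Birkh\"auser, 1986, 225--239.

\bibitem{T15} G. Tenenbaum, \emph{Introduction to analytic and probabilistic number theory}, third edition, American Mathematical Society, 2015.

\bibitem{V89} R. C. Vaughan, \emph{A new iterative method in Waring's problem}, Acta Math. 162 (1989), 1--71.

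\bibitem{V97} R. C. Vaughan, \emph{The Hardy--Littlewood method}, second edition, Cambridge University Press, 1997.

\bibitem{W13} T. D. Wooley, \emph{On Waring's problem: some consequences of Golubeva's method}, J. London Math. Soc. (2) 88 (2013), 699--715.

\bibitem{W14} T. D. Wooley, \emph{On Waring's problem: two squares, two cubes and two sixth powers}, Q. J. Math. 65 (2014), 305--317.

\bibitem{Z} L. Zhao, \emph{Exceptional sets in Waring's problem: two squares and $s$ biquadrates}, arXiv:1402.3039.

\end{thebibliography}

\end{document}
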